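\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\disk}{\mathbb D}
\newcommand{\half}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\itf}[1]{f^{\circ #1}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{The Shape of Hyperbolic Components\\
for Exponential Maps and for the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
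We consider the families $z\mapsto e^z+\kappa$ and $z\mapsto z^d+\kappa$.
We prove that the multiplier of a periodic orbit, as a function of
$\kappa$, has no critical values in a neighborhood of the unit circle
which depends neither on the period nor on the family. We deduce that the
parametrization of every hyperbolic component by its multiplier continues
analytically a definite distance beyond the boundary, with universal
distortion bounds. In particular, every hyperbolic component of the
Mandelbrot set contains a disk of radius comparable to its diameter, the
diameters are square summable, and satellite components obey the $1/q^2$
law up to universal constants.

\medskip\noindent{\bf R\'esum\'e.}
Pour les familles $e^z+\kappa$ et $z^d+\kappa$, le param\'etrage d'une
composante hyperbolique par le multiplicateur se prolonge au-del\`a du
bord, avec des bornes de distorsion universelles. Les diam\`etres des
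composantes hyperboliques de l'ensemble de Mandelbrot sont donc de carr\'e
sommable.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}

Un point critique du multiplicateur $\mu$ fournit une diff\'erentielle
quadratique invariante, \`a p\^oles doubles le long du cycle. La masse
qu'elle perd par image directe vaut $2\pi\log|\mu|$. Nous montrons que
cette perte ne peut pas \^etre petite, en faisant un changement
d'\'echelle au point du cycle pr\`es duquel la diff\'erentielle est la
plus grande. Il y a deux cas. (1)~Si les points du cycle sont bien
s\'epar\'es, un lacet autour de valeurs singuli\`eres produit une seconde
branche inverse, incompatible avec l'absence de perte. (2)~Sinon, le cycle
entoure un cycle de p\'eriode plus petite, et le principe du maximum donne
une contradiction. Une borne sur le nombre de cycles de p\'eriode donn\'ee
et de multiplicateur born\'e, \'eloign\'e de $1$, fournit ensuite les
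estimations de distorsion.

\section{Introduction}

This note is about two kinds of families with a single singular value
$\kappa\in\C$: the exponential maps $f_\kappa(z)=e^z+\kappa$, and the
unicritical polynomials $f_\kappa(z)=z^d+\kappa$ of any degree $d\ge2$.
The study of their parameter spaces goes back to Douady and Hubbard
\cite{DH} for $d=2$, and to Baker and Rippon \cite{BR}, Eremenko and
Lyubich \cite{EL}, and Devaney, Goldberg and Hubbard \cite{DGH} for
exponential maps.

Let $W$ be a {\em hyperbolic component of period $n$}, that is, a
component of the set of parameters for which $f_\kappa$ has an attracting
orbit of period $n$. (Periods are always exact.) The multiplier $\mu$ of
this orbit is a covering map from $W$ onto $\disk^*$, once the center of
$W$ is removed in the polynomial case. Hence there is a holomorphic map
$\Psi_W\colon\half^-\to W$, defined on the left half plane, with
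$\mu(\Psi_W(t))=e^t$; we fix any such map. For exponential maps, $\Psi_W$
is a conformal isomorphism. Schleicher \cite{S} showed that it extends to
a homeomorphism between the closures, as conjectured by Baker and Rippon
and by Eremenko and Lyubich. The proof, given in full by Rempe and
Schleicher \cite{RS}, rests on the combinatorics of parameter rays. Like
the corresponding theorem in \cite{DH}, it gives no control on the shape
of $W$ as the period grows.

Our main result provides such control for all components at once.

\begin{theorem}\label{ThmMain}
There are absolute constants $\eta>0$ and $C>1$ such that the following
holds for every hyperbolic component $W$, of any period $n$, in any of
these families.
\begin{enumerate}
\item[(a)] The map $\Psi_W$ extends holomorphically to the half plane
$\Re t<2\eta$. If $e^t\neq1$, then $f_{\Psi_W(t)}$ has an orbit of period
$n$ with multiplier $e^t$.
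\item[(b)] All zeros of $\Psi_W'$ are simple. They form the set $Z_W$ of
those $t\in2\pi i\Z$ for which the parabolic orbit of $f_{\Psi_W(t)}$ has
period $n$.
\item[(c)] Put $\delta_W(t)=\min\{1,\dist(t,Z_W)\}$. If $t$ and $t'$ have
real parts in $[-1,\eta]$ and $|t-t'|\le10$, then
\[
 \frac{|\Psi_W'(t)|}{\delta_W(t)}\le C\,\frac{|\Psi_W'(t')|}{\delta_W(t')}\,.
\]
\end{enumerate}
\end{theorem}

By part (a), every internal ray of an exponential hyperbolic component
lands in $\C$. This is the statement to which the main theorem of \cite{S}
is reduced there, so we obtain a proof of that theorem without parameter
rays. Part (c) has the following consequence for the Mandelbrot set. We
write $\asymp$ for equality up to an absolute multiplicative constant.

\begin{corollary}\label{CorMandel}
Let $W$ be a hyperbolic component of the Mandelbrot set, and let
$c_W\colon\disk\to W$ be the inverse of its multiplier map.
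\begin{enumerate}
\item[(a)] The map $c_W$ extends holomorphically to $|\mu|<e^{2\eta}$. For
$|\mu|\le e^\eta$, we have $|c_W'(\mu)|\asymp\diam W$ if $W$ is a
satellite component, and $|c_W'(\mu)|\asymp|1-\mu|\diam W$ if $W$ is
primitive.
\item[(b)] $W$ contains a disk of radius $\asymp\diam W$. Consequently
$\sum_W(\diam W)^2<\infty$, and the diameters of the hyperbolic components
tend to $0$ as the period tends to $\infty$.
\item[(c)] Let $W'$ bifurcate from $W$ at internal angle $p/q\in(0,1)$, in
lowest terms. Then $\diam W'\asymp q^{-2}\diam W$ if $W$ is a satellite
component, and $\diam W'\asymp q^{-2}\sin(\pi p/q)\diam W$ if $W$ is
primitive.
\end{enumerate}
\end{corollary}

As far as we know, these statements are new. Shrinking of the diameters
would follow from local connectivity of the Mandelbrot set. The factor
$q^{-2}$ in the derivative at the root was found by Guckenheimer and
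McGehee \cite{GM}; to turn it into an estimate of size, one needs
distortion bounds. Whole limbs are estimated by the
Pommerenke--Levin--Yoccoz inequality \cite{H}, which gives $O(1/q)$ for
fixed $W$, and by Kapiamba \cite{K}, who obtains $O(1/q^2)$ for certain
near-parabolic limbs of the main cardioid.

The closest earlier work is that of Levin \cite{L}. He extended $c_W$ to
an explicit domain, which shrinks to $\disk$ as the period grows. The
obstruction to a uniform extension consists of the critical values of the
multiplier. Belova and Gorbovickis \cite{BG} computed them for low
periods, with the geometry of hyperbolic components in view. Most of this
note is devoted to removing this obstruction.

\begin{theorem}\label{ThmCrit}
There is an absolute constant $\eta>0$ such that $d\mu/d\kappa\ne0$ for
every periodic orbit, in any of the families, whose multiplier satisfies
$0<|\mu|<e^{2\eta}$ and $\mu\ne1$.
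\end{theorem}

The proof starts from an invariant quadratic differential and its mass
balance, as in the work of Epstein \cite{E} and Levin \cite{L}. We rescale
this differential at the point of the orbit near which it is largest; this
is in the spirit of the ``smallest interval'' argument of real dynamics.
We compare that point with a typical point of the orbit, which is chosen
by a variant of a counting lemma of Benjamini and Schramm \cite{BS}. The
argument is by contradiction and does not give a value for $\eta$.

\section{Critical Points of the Multiplier}

We write $f=f_\kappa$ and $\phi^*Q=(Q\circ\phi)(\phi')^2$, and we denote
open disks by $D(p,r)$. Integrals over planar sets are with respect to
area. The iterate $\itf k$ is a covering over the complement of the set
$S_k=\{\kappa,f(\kappa),\dots,\itf{(k-1)}(\kappa)\}$. Let
$X=\{p_j\colon j\in\Z/n\Z\}$ be an orbit of period $n$, where
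$f(p_j)=p_{j+1}$, and suppose that its multiplier $\mu$ is neither $0$ nor
$1$. Put $F=\itf n$.

\begin{lemma}\label{LemQ}
Suppose that $d\mu/d\kappa=0$. Then there is a function
\[
 Q(z)=\sum_j\left(\frac1{(z-p_j)^2}+\frac{b_j}{z-p_j}\right)
\]
such that $Q(z)=O(z^{-3})$ at $\infty$ and $f^*Q-Q$ is holomorphic near
$X$. For every $k\ge1$, it satisfies $Q=\sum_\phi\phi^*Q$, where $\phi$
runs through the inverse branches of $\itf k$. The functions
$L_k=\sum_\phi|\phi^*Q|-|Q|$ are non-negative and increase with $k$, and
\begin{equation}\label{EqLoss}
 \int_\C L_k=2\pi k\log|\mu|\,.
\end{equation}
\end{lemma}

\begin{proof}
The polar parts of $f^*Q$ and $Q$ agree along $X$ if and only if
\begin{equation}\label{EqRec}
 b_j=f'(p_j)\,b_{j+1}+f''(p_j)/f'(p_j)\qquad\text{for all $j$.}
\end{equation}
Since $\mu\ne1$, this system has a unique solution. Let a dot denote
$d/d\kappa$, so that $\dot p_{j+1}=f'(p_j)\dot p_j+1$. Then
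\[
 0=\frac{\dot\mu}{\mu}=\sum_j\frac{f''(p_j)}{f'(p_j)}\,\dot p_j
 =\sum_jb_j\dot p_j-\sum_jb_{j+1}(\dot p_{j+1}-1)=\sum_jb_j\,.
\]
Multiply \eqref{EqRec} by $(f(p_j)-\kappa)/f'(p_j)$, which equals $p_j/d$
for polynomials and $1$ for exponential maps, and sum over $j$. In both
cases this gives $n+\sum b_jp_j=0$. Thus $Q(z)=O(z^{-3})$.

For $k=1$, the function $Q-\sum_\phi\phi^*Q$ is therefore integrable on
$\C$ and holomorphic on $\C\sm\{\kappa\}$. So it has at most a simple pole
at $\kappa$ and is $O(z^{-3})$ at $\infty$, and hence it vanishes.
Iteration gives the identity for all $k$, and the triangle inequality
gives $0\le L_k\le L_{k+1}$.

Let $V_\eps=\C\sm\bigcup_jD(p_j,\eps)$. The integral of $L_k$ over
$V_\eps$ is the integral of $|Q|$ over $(\itf k)^{-1}(V_\eps)$, minus the
integral of $|Q|$ over $V_\eps$. Near $p_j$, the first set omits an
asymptotically round disk of radius $\eps/|(\itf k)'(p_j)|$. The integral
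of $|Q|$ over the omitted disks that do not meet $X$ tends to $0$ with
$\eps$. So the difference tends to
$2\pi\sum_j\log|(\itf k)'(p_j)|=2\pi k\log|\mu|$.
\end{proof}

We use the functions $L_k$ through the following inequality. If
$\phi_1,\dots,\phi_l$ are distinct inverse branches of $\itf k$, then
\begin{equation}\label{EqAlign}
 \sum_{i=1}^l|\phi_i^*Q|+\Bigl|Q-\sum_{i=1}^l\phi_i^*Q\Bigr|\le|Q|+L_k\,.
\end{equation}

The lemma shows that $|\mu|\ge1$ and $n\ge2$ at a critical point. {\em
Suppose from now on that Theorem~\ref{ThmCrit} is false.} Then there is a
sequence of maps $f$ and orbits $X$ as in Lemma~\ref{LemQ}, with
$1\le|\mu|\le2$ and $|\mu|\to1$. The period and the family may vary. We
suppress the index of this sequence, take all limits along it, and pass to
subsequences without comment.

We attach two scales to the orbit. Put $s_j=|(\itf j)'(p_0)|\,|\mu|^{-j/n}$.
This is periodic in $j$, and
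\[
 |(\itf k)'(p_j)|=|\mu|^{k/n}s_{j+k}/s_j\,.
\]
Let $\psi_j$ be the inverse branch of $F$ which fixes $p_j$, and let
$R_j<\infty$ be the radius of the largest disk around $p_j$ to which it
extends. Define
\[
 R=\min_jR_j/s_j\,,\qquad r=\min_{i\ne j}|p_i-p_j|/s_j\,.
\]

\begin{lemma}\label{LemScales}
There is an absolute constant $c>0$ such that $Rs_j\le R_j\le Rs_j/c$ for
all $j$. Moreover, for $0\le k\le2n$, both $\itf k$ and the inverse branch
of $\itf k$ sending $p_j$ to $p_{j-k}$ are defined and univalent on
$D(p_j,cRs_j)$.
\end{lemma}

\begin{proof}
Since $|\psi_j'(p_j)|\le1$, the Koebe distortion theorem shows that
$\psi_j\circ\psi_j$ is defined on $D=D(p_j,c_1R_j)$, with $c_1$ absolute.
Postcomposing with iterates of $f$, we obtain on $D$ the inverse branches
$\phi$ along the orbit of all orders $k\le2n$. By the $1/4$-theorem,
$\phi(D)$ contains the disk around $p_{j-k}$ of radius
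$c_1R_js_{j-k}/(16s_j)$, and $\itf k$ is univalent there. For $k<n$, the
branch $\psi_{j-k}=\phi\circ\psi_j\circ\itf k$ is defined on this disk.
Hence $R_{j-k}/s_{j-k}\ge(c_1/16)R_j/s_j$ for all $j$ and $k$, and all
claims follow.
\end{proof}

Put $\rho_j=c_0\min\{r,R\}\,s_j$ and $B_j=D(p_j,\rho_j)$. Here $c_0$ is a
small absolute constant, chosen so that two conditions hold: the disks
$D(p_j,10\rho_j)$ are disjoint; and on these disks, the maps of
Lemma~\ref{LemScales} multiply the distance to the center by
$\rho_{j\pm k}/\rho_j$, up to a factor of $1.1$. The radii $\rho_j$ do not
depend on which point of $X$ is called $p_0$. We number the orbit so that
$\max_{\partial B_j}|Q|$ is {\em largest} for $j=0$, and we set
\[
 M_j=\rho_j^2\max_{\partial B_j}|Q|\,,\qquad M=M_0\,,\qquad
 Q_j(z)=\rho_j^2\,Q(p_j+\rho_jz)/M\,.
\]
The maximum principle gives
\begin{equation}\label{EqMax}
 |Q|\le M/\rho_0^2\ \text{ on }\C\sm\bigcup_jB_j\,,\qquad
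 |z-p_j|^2|Q(z)|\le M_j\ \text{ on }B_j\,.
\end{equation}
In particular, $M\ge1$.

\begin{lemma}\label{LemLimit}
(a) For any choice of indices $j$, the functions $Q_j$ converge on
$\disk^*$ to a meromorphic function on $\disk$ which is not identically
zero.

(b) The functions $Q_0$ converge on all of $\C$, outside a discrete set,
to a meromorphic function $Q_*\not\equiv0$. In the same coordinate, the
disks $B_j$ converge to a locally finite family of disks, outside of which
$|Q_*|\le1$.
\end{lemma}

\begin{proof}
Let $E\subset D(p_j,5\rho_j)$ and $k\le n$. The sets
$f(E),\dots,\itf k(E)$ are disjoint. Applying \eqref{EqAlign} to one
inverse branch of $f$ at each step, and then \eqref{EqLoss}, we get
\begin{equation}\label{EqTransport}
 \int_E|Q|\le\int_{\itf k(E)}|Q|+2\pi\log|\mu|\,.
\end{equation}

First let $E$ be the annulus $\rho_j/2<|z-p_j|<2\rho_j$, and map it
forward to $p_0$. By \eqref{EqMax}, the right side of \eqref{EqTransport}
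is $O(M)$. The mean value inequality then gives $M_j=O(M)$.

Next, $z^2Q_0(z)$ is holomorphic and bounded by $100$ for $|z|<10$, and
its maximum modulus on the unit circle is $1$. By normality, the integral
of $|Q_0|$ over $1/4<|z|<1/2$ has an absolute positive lower bound. Map
this annulus forward to $p_j$. Since $\log|\mu|\to0$, we see from
\eqref{EqTransport} that the integral of $|Q_j|$ over $1/5<|z|<3/5$ is
also bounded below. This proves (a), and it shows that $M_j\asymp M$.

By the choice of $p_0$, we have $M_j/\rho_j^2\le M/\rho_0^2$. So all
ratios $\rho_j/\rho_0$ are bounded below. Since the disks
$D(p_j,10\rho_j)$ are disjoint, for each $A$ only boundedly many $B_j$
meet $D(p_0,A\rho_0)$, and their radii are $O(A\rho_0)$. Now (b) follows
from \eqref{EqMax} and (a).
\end{proof}

The next lemma says that a finite set looks sparse from most disks in a
large disjoint family.

\begin{lemma}\label{LemCount}
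Let $S\subset\C$ be finite, let $\sigma,\delta\in(0,1)$, and let $N\ge2$.
Consider a family of disks $D(x_i,r_i)$ such that the disks
$D(x_i,\sigma r_i)$ are disjoint. The number of $i$ for which $D(x_i,r_i)$
contains $N$ points of $S$ at mutual distances at least $\delta r_i$ is
$O\bigl(\sigma^{-2}|S|\log(2/\delta)/N\bigr)$.
\end{lemma}

\begin{proof}
Enumerate $S$ so that each point $y$ is as far as possible from the set of
its predecessors, and call this distance $\ell(y)$; for the first point,
put $\ell=\infty$. Then $\ell$ is non-increasing. So for each $a>0$, the
points with $\ell(y)\ge a$ have mutual distances at least $a$, and every
point of $S$ is at distance less than $a$ from one of them.

If $i$ is as in the statement, then $D(x_i,2r_i)$ contains at least $N$
points with $\ell(y)\ge\delta r_i/2$. At most one of them has
$\ell(y)\ge4r_i$; assign the others to $i$. If $y$ is assigned to $i$,
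then $\ell(y)/4<r_i\le2\ell(y)/\delta$. This allows $O(\log(2/\delta))$
dyadic ranges for $r_i$. By disjointness, each range contains
$O(\sigma^{-2})$ indices to which $y$ is assigned.
\end{proof}

For our sequence of orbits, we may assume that one of the following holds:
\begin{description}
\item[(1)] $r/R$ is bounded below: the points of $X$ are separated on the
scale on which $F$ is univalent;
\item[(2)] $r/R\to0$, as happens near a satellite bifurcation.
\end{description}

\section{Excluding Invariant Differentials}

We show that each of the two cases leads to a contradiction.

\medskip
{\bf (1)} Here $\rho_j\ge\sigma R_j$ for some $\sigma>0$ which is fixed
along the sequence. We first choose a typical index $j$. By
\eqref{EqLoss}, at least half of the indices satisfy
\begin{equation}\label{EqTypical}
 \int_{B_j}L_{2n}\le8\pi\log|\mu|\,.
\end{equation}
Apply Lemma~\ref{LemCount} to $S_{2n}$ and the disks $D(p_j,4R_j)$, with
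$N=\lceil\delta^{-1/2}\rceil$. If $\delta$ is small in terms of $\sigma$,
it counts fewer than $n/4$ indices. So there is a $j$ which satisfies
\eqref{EqTypical} and for which $S_{2n}\cap D(p_j,4R_j)$ is covered by $N$
disks of radius $4\delta R_j$. The sum of these radii is
$O(\delta^{1/2}R_j)$. Thus, for a fixed small $\delta$, we can find two
curves at distance at least $2\delta R_j$ from $S_{2n}$: a circle around
$p_j$ of radius between $2R_j$ and $3R_j$, and a radial segment joining
this circle to a point $x$ with $|x-p_j|=\rho_j/2$. Let $\gamma$ be the
loop which runs from $x$ along the segment, around the circle, and back.
Put $\Delta=D(x,\delta R_j)\subset B_j$.

Let $\phi$ be an inverse branch of $\itf k$ along the orbit, defined on
$B_j$, with $n\le k\le2n$. We claim that {\em continuation of $\phi$ along
$\gamma$ yields a different branch $\tilde\phi$ on $\Delta$.} Otherwise
the circle lifts to a Jordan curve on which $\itf k$ is injective. By the
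argument principle, $\itf k$ maps the interior of this curve conformally
onto the interior of the circle. Then $\phi$ extends to $D(p_j,2R_j)$, and
so does $\psi_j=\itf{(k-n)}\circ\phi$. This contradicts the definition of
$R_j$ and proves the claim.

Now choose $k\in[n,2n)$ so that $\phi(p_j)=p_0$. Use the coordinates
$(z-p_j)/\rho_j$ in the domain and $(z-p_0)/\rho_0$ in the range. The loop
$\gamma$ has bounded length and stays at a definite distance from
$S_{2n}$. By the distortion theorem, $\phi$ and $\tilde\phi$ converge to
univalent maps on $\disk$ and on the limit of $\Delta$, respectively. We
keep the same names for the limits. Let $\widehat Q$ be the limit of
$Q_j$. By \eqref{EqAlign} and \eqref{EqTypical},
\[
 |\phi^*Q_*|+|\tilde\phi^*Q_*|
 +|\widehat Q-\phi^*Q_*-\tilde\phi^*Q_*|\le|\widehat Q|
\]
on the limit of $\Delta$. So the meromorphic functions
$\theta=\phi^*Q_*/\widehat Q$ and
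$\tilde\theta=\tilde\phi^*Q_*/\widehat Q$ are real and non-negative, with
sum at most $1$. Hence they are constant. Neither of them is zero, because
$Q_*$ is meromorphic on all of $\C$ and $Q_*\not\equiv0$. Therefore
$0<\theta<1$.

Since $Q-\phi^*Q$ is holomorphic on $B_j$, its rescaled limit
$(1-\theta)\widehat Q$ is holomorphic on $\disk$. So the polar part of
$Q_j$ tends to zero, that is, $(1+|b_j|\rho_j)/M\to0$. The polar part of
$Q$ at any other $p_i$ is obtained from that at $p_j$ by pulling back
under an iterate of $f$ which is univalent on $D(p_i,10\rho_i)$. Hence
$|b_i|\rho_i=O(1+|b_j|\rho_j)$ for all $i$, and $Q_*$ has no poles. By
Lemma~\ref{LemLimit}\,(b) and the maximum principle, $Q_*$ is bounded. So
it is a non-zero constant.

Finally, let $\psi$ be the rescaled limit of $\psi_j$. As before,
\eqref{EqAlign} and \eqref{EqTypical} show that $\psi^*\widehat Q$ is a
positive constant multiple of $\widehat Q$ near $0$. Since $\widehat Q$ is
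a constant multiple of $(\phi')^2$, the germ $\phi\circ\psi\circ\phi^{-1}$
has constant real derivative. It fixes $0$ with multiplier of modulus $1$,
so $\psi\circ\psi=\id$. Thus $\psi_j\circ\psi_j$ tends to the identity in
the rescaled coordinate. By normality and the identity theorem, so does
its continuation along $\gamma$. By the claim, these are two different
inverse branches of $\itf{2n}$ on $\Delta$, so their images are disjoint.
This is a contradiction.

\medskip
{\bf (2)} Suppose that $r/R\to0$. We will show that the entire function
$Q\cdot(F-\id)^2$ is almost constant near $X$, and then find a zero of it.

\smallskip
{\em The symmetry group.} Choose $a\in\C$ with $|a|=rs_0$. For
$0\le j\le2n$, we call $z\mapsto p_j+a(\itf j)'(p_0)\,z$ the {\em chart
$j$}. By Lemma~\ref{LemScales} and the distortion theorem, the map
$\itf k$, read from chart $j$ to chart $j+k$, tends to the identity
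locally uniformly on $\C$. The convergence is uniform in $j,k\in[0,n]$.

Read within a single chart, $F$ is therefore close to $z\mapsto\mu z$. By
the definition of $r$, in some chart $F$ has a fixed point of modulus
close to $1$. Hence $\mu\to1$, and $F\to\id$ in all charts. It follows
that if $p_{j+m}$ tends to a point $\lambda$ in chart $j$ for some choice
of $j$, then it does so uniformly for all $j$. (The offset $m\in[0,n)$
varies along the sequence.) In this situation,
\[
 \frac{(\itf m)'(p_j)}{(\itf m)'(p_0)}
 =\frac{(\itf j)'(p_m)}{(\itf j)'(p_0)}\to1
\]
uniformly in $j$. The geometric mean of the $n$ numbers $|(\itf m)'(p_j)|$
is $|\mu|^{m/n}$, which tends to $1$. So $\itf m$ converges, in all
charts, to one and the same Euclidean motion $g$ with $g(0)=\lambda$.

In particular $s_m/s_0\to1$, so in chart $0$ all other points of $X$ are
at distance at least $1-o(1)$ from $p_m$. Thus $X$ converges in all charts
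to the same set $\Lambda$, whose points have mutual distances at least
$1$, and each $\lambda\in\Lambda$ determines its offset $m$. We choose the
argument of $a$ so that $1\in\Lambda$. Since $F\to\id$, the motions $g$
form a group $G$. It is abelian and acts simply transitively on $\Lambda$.
So $G$ is a non-trivial finite group of rotations, or the group of integer
translations, or a lattice of translations.

Call a compact set $E\subset\C$ {\em small} if $g(E)\cap E=\emptyset$ for
all $g\in G\sm\{\id\}$. If $E$ is small and is placed in chart $0$, then
the sets $f(E),\dots,\itf n(E)$ are eventually disjoint. Indeed, suppose
that $\itf i(E)$ meets $\itf j(E)$, where $i\ne j$ and $s_i\ge s_j$. Then
$p_j$ is bounded in chart $i$, and the offset $j-i$ yields a $g\ne\id$
with $g(E)\cap E\ne\emptyset$.

\smallskip
{\em The limit differential.} For $0\le j\le n$, let $U_j$ be the
differential $(\itf j)^*Q/M$, written in chart $0$. By
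Lemma~\ref{LemLimit}\,(b), $U_0$ tends to a meromorphic function
$U\not\equiv0$. Its poles lie in $\Lambda$, and it is bounded outside the
$1/4$-neighborhood of $\Lambda$. On any fixed disk, the differences
$U_j-U_0$ are eventually holomorphic. Indeed, if $\itf j(z)\in X$, then
$F(z)$ is a point of $X$ and is fixed by $F$; by injectivity it equals
$z$; and along $X$ the polar parts agree.

Pulling back \eqref{EqAlign} by $\itf{(j+1)}$ bounds
$|U_j|+|U_{j+1}-U_j|-|U_{j+1}|$ by the pull-back of $L_1/M$. We sum over
$j$, and use \eqref{EqLoss}, the disjointness just proved, and $M\ge1$.
For every small set $E\subset\C\sm\Lambda$, we eventually have
\begin{equation}\label{EqChain}
 \int_E\Bigl(|U_0|+\sum_{j=0}^{n-1}|U_{j+1}-U_j|-|U_n|\Bigr)
 \le2\pi\log|\mu|\,.
\end{equation}
Let $\Omega$ be the plane minus $\Lambda$, the zeros of $U$, and the
center of rotation if there is one. Every point of $\Omega$ has a small
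neighborhood. Since $U_n=F^*U_0\to U$, it follows from \eqref{EqChain}
that $U_j\to U$ locally uniformly on $\Omega$, uniformly in $j$. In
particular, $g^*U=U$ for all $g\in G$.

\smallskip
{\em The limit vector field.} We continue to work in chart $0$. Put
\[
 \eps=\max_{|z|=1}|F(z)-z|\,,\qquad h=U_n/U_0-1\,.
\]
Then $\log|\mu|\le|\mu-1|\le\eps$, and $h\to0$ on $\Omega$. We have the
identity
\[
 1+|h|-|1+h|=\frac{2(|h|-\Re h)}{1+|h|+|1+h|}\,.
\]
So \eqref{EqChain} implies that for every small set $E\subset\Omega$,
eventually
\begin{equation}\label{EqFirstOrder}
 \int_E|U_0|\,\bigl(|h|-\Re h\bigr)\le7\eps\,.
\end{equation}
By the mean value inequality, $\Re h/\eps$ is locally bounded below on
$\Omega$. At points of $\Omega\cap\disk$, we have $h=O(\eps)$ by the
definition of $\eps$. As $\Omega$ is connected, $h/\eps$ is locally
bounded on $\Omega$.

Along any path in $\Omega$, the function $u(z)=\int_z^{F(z)}\sqrt{U_0}$
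satisfies
\[
 u'=\sqrt{U_0}\,\bigl(\sqrt{1+h}-1\bigr)=O(\eps)\,,\qquad
 u=(F-\id)\sqrt{U_0}\,(1+o(1))\,.
\]
Starting the path in $\disk$, we find that $(F-\id)/\eps$ is locally
bounded on $\Omega$, and hence on $\C$ by the maximum principle. So it
converges to an entire function $\xi\not\equiv0$ which vanishes on
$\Lambda$. Since $F$ commutes with $f$, we have $\xi\circ g=g'\cdot\xi$
for all $g\in G$. Since $\xi$ has at least two zeros, {\em $\xi$ is not
affine}. By Liouville's theorem, $G$ is not a lattice.

The holomorphic functions $(U_n-U_0)/\eps$ converge to
\[
 I=\xi U'+2\xi'U\,,
\]
which is therefore entire. By \eqref{EqFirstOrder}, the function
$|U|\,(|I/U|-\Re(I/U))$ has finite integral over a fundamental domain of
$G$.

We claim that $I\equiv0$. Suppose not, and consider an end of $\C$ (if $G$
is finite) or of $\C/\Z$ (if $G=\Z$). Use the coordinate $w=1/z$ or
$w=e^{\pm2\pi iz}$ in which this end is $w=0$. The area element of the
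$z$-plane is at least a constant multiple of $|w|^{-2}$ times that of the
$w$-plane. The function $U$ is bounded near $w=0$, so it has some order
$k\ge0$ there. By the finiteness of the integral and the mean value
inequality, the negative part of $\Re(I/U)$ grows at most like a power of
$1/|w|$. So $I/U$ has no essential singularity, and $I$ has some order
$l\in\Z$ at $w=0$. If $l\le0$ and $l<k$, then $I/U$ has a pole, the
integrand is bounded below in some sector at $w=0$, and the integral
diverges. So at each end, either $l>0$ or $l=k=0$. It follows that $I$ is
bounded, hence a non-zero constant, and that $U$ has a non-zero limit at
each end. Then $(\xi\sqrt U)'=I/(2\sqrt U)$ is bounded near the ends. So
$\xi(z)=O(|z|)$ and $\xi$ is affine, which is false. This proves the
claim.

Since $(U\xi^2)'=\xi I=0$, the function $U\xi^2$ is a constant
$\beta\ne0$. If $G$ is finite, this is already impossible: the invariant
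vector field $\xi$ vanishes at the center of rotation, and this point is
not in $\Lambda$, so it is not a pole of $U$. Hence $G=\Z$ and
$\Lambda=\Z$.

\smallskip
{\em The enclosed periodic point.} We return to the original plane. The
function
\[
 H(z)=Q(z)\,(F(z)-z)^2/(M\eps^2)
\]
is entire. In chart $0$, we have
$H\circ\itf j=U_j\cdot(F-\id)^2\eps^{-2}(1+o(1))$. This tends to $\beta$
on $\Omega$, uniformly in $j$. By the maximum principle, $H\to\beta$
locally uniformly in all charts.

Let $m$ be the offset of $1\in\Lambda$, and let $\Gamma$ be the closed
polygon with vertices $p_0,p_m,p_{2m},\dots$. In chart $j$, the edge from
$p_{j+km}$ to $p_{j+(k+1)m}$ tends to $[k,k+1]$ for each fixed $k$.
Suppose that two edges meet, and consider the chart at the initial point
of the longer one. Both edges are bounded in this chart, and $X$ tends to
$\Z$. So the two edges are consecutive and share only a vertex. Thus
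$\Gamma$ is a Jordan curve.

In all charts, $\itf m$ tends to $z\mapsto z+1$. So along $\Gamma$, the
vector $\itf m(z)-z$ is non-zero and almost tangent to $\Gamma$. By the
theorem of turning tangents and the argument principle, $\itf m$ has
exactly one fixed point $\alpha$ inside $\Gamma$. Since $0<m<n$, we have
$\alpha\notin X$.

The point $F(\alpha)$ is also fixed by $\itf m$. The linear homotopy from
$\Gamma$ to $F\circ\Gamma$ is short in all charts, so it meets no fixed
point of $\itf m$. Hence $\Gamma$ and $F\circ\Gamma$ have the same winding
number around $F(\alpha)$, and this number is non-zero by the argument
principle. So $F(\alpha)$ lies inside $\Gamma$, and $F(\alpha)=\alpha$.
Therefore $H(\alpha)=0$. But eventually $|H-\beta|<|\beta|$ on $\Gamma$,
hence also inside $\Gamma$. This is a contradiction.

\medskip
Both cases are impossible, and Theorem~\ref{ThmCrit} is proved. We fix
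$\eta$ as in that theorem, with $e^{2\eta}\le2$.

\section{Continuation Beyond the Boundary}

Two more ingredients are needed. The first one is essentially classical
and describes what happens at $\mu=1$.

\begin{lemma}\label{LemParabolic}
Suppose that orbits of period $n$, with multipliers tending to $1$,
converge to an orbit of $f_{\kappa_0}$ of period $m=n/q$. Then the nearby
pairs consisting of a parameter and an orbit of period $n$ with multiplier
$\mu\ne1$ are parametrized by $\mu$, and the parameter $\kappa(\mu)$ is
holomorphic at $\mu=1$. If $q=1$, then $\kappa'$ has a simple zero at $1$.
If $q\ge2$, then
\[
 \kappa'(1)=-\frac{\lambda(\kappa_0)}{q^2\,\lambda'(\kappa_0)}\ne0\,,
\]
where $\lambda(\kappa)$ is the multiplier of the orbit of period $m$.
\end{lemma}

\begin{proof}
Let $\{p_j\}$ be the limit orbit. Its multiplier is a root of unity, of
some order $q'$ dividing $q$. Each cycle of parabolic basins contains the
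singular value, so there is only one such cycle. Hence $p_0$ has
multiplicity $q'+1$ as a fixed point of both $\itf{mq'}$ and $\itf n$.
These two maps thus have the same fixed points near $p_0$ after
perturbation, so $q'=q$.

Let $q\ge2$. By Theorem~\ref{ThmCrit}, $\lambda'(\kappa_0)\ne0$. For
$\kappa\ne\kappa_0$, the point $p_0$ splits into one point of period $m$
and $q$ points on a single orbit of period $n$, with multiplier
$\mu(\kappa)$. The sum $1/(1-\lambda^q)+q/(1-\mu)$ of the residues of
$1/(z-f_\kappa^{\circ n}(z))$ at these points stays bounded as
$\kappa\to\kappa_0$. This gives $\mu'(\kappa_0)=-q^2\lambda'/\lambda$, as
required.

Let $q=1$. We have
$f_\kappa^{\circ n}(z)-z=a(z-p_0)^2+b(\kappa-\kappa_0)+\cdots$ with
$a\ne0$. Here $b=\sum_{j=1}^nb_j$, where $b_j=(\itf{(n-j)})'(p_j)$
satisfies $b_j=f'(p_j)b_{j+1}$. Suppose that $b=0$. The proof of
Lemma~\ref{LemQ} then shows that $Q=\sum b_j/(z-p_j)$ is integrable and
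that $Q=\sum_\phi\phi^*Q$, with $L_1=0$. So each $\phi^*Q/Q$ is a
non-negative constant, and these constants have sum $1$. For a branch
along the orbit, the constant is $1$ because the polar parts agree. So
$\phi^*Q\equiv0$ for the other branches, which is absurd. Hence $b\ne0$.
The fixed points near $(\kappa_0,p_0)$ thus form a smooth curve with
coordinate $z$, on which $\kappa-\kappa_0\sim-(a/b)(z-p_0)^2$ and
$\mu-1\sim2a(z-p_0)$.
\end{proof}

The second ingredient takes the place of univalence for the extension of
$\Psi_W$.

\begin{lemma}\label{LemValence}
For every $\eps>0$ there is an $N(\eps)$ with the following property. Each
map $f$ in any of the families has, for each $n$, at most $N(\eps)$ orbits
of period $n$ with $0<|\mu|\le2$ and $|\mu-1|\ge\eps$.
\end{lemma}

\begin{proof}
Consider any finite set of fixed points $p$ of $F=\itf n$ with such
multipliers. We show that it has $O(n)$ elements, with a constant
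depending only on $\eps$. Let $R_p$ be the radius of the largest disk
around $p$ to which the inverse branch of $F$ fixing $p$ extends. There is
a point $a_p\in S_n$ with $|a_p-p|=R_p$. By the $1/4$-theorem, $F$ maps
$D(p,R_p/8)$ into $D(p,R_p)$. Since $|F'(p)-1|\ge\eps$, Cauchy's estimates
give a $\sigma=\sigma(\eps)>0$ such that $p$ is the only fixed point in
$D(p,2\sigma R_p)$. So the disks $D(p,\sigma R_p)$ are disjoint.

Let $A$ be a large absolute constant, and put $Y_p=S_n\cap D(p,AR_p)$. By
Lemma~\ref{LemCount} with $N=2$, only $O(n)$ points $p$ have
$\diam Y_p\ge R_p/A$. Discard them. Any two of the remaining sets $Y_p$
are nested or disjoint, so at most $2n$ different sets occur. It remains
to bound the number of points which share one set $Y$. Among these, let
$p$ have the largest radius $R_p$. All the others lie in $D(p,3R_p)$.

The annulus $R_p/A<|z-a_p|<AR_p/2$ does not meet $S_n$, so $F$ is a
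covering over it. The density of its hyperbolic metric at $p$ is
$O(1/(R_p\log A))$. Since $|F'(p)|\le2$, the same bound holds for the
component of its preimage which contains $p$. It therefore also holds for
the component $V$ of $F^{-1}(D(a_p,AR_p/2))$ which contains $p$. The
domain $V$ is simply connected. So if $A$ is large enough, the
$1/4$-theorem gives $V\supset D(p,6R_p)$. Thus $|F(z)-z|\le AR_p$ on
$D(p,6R_p)$. By Cauchy's estimates, our fixed points in $D(p,3R_p)$ have
mutual distances at least a constant multiple of $\eps R_p/A$. So their
number is bounded in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We begin with polynomials. Fix $d$ and $n$. The pairs $(\kappa,X)$, where
$X$ is an orbit of period $n$ with $\mu\ne1$, form a Riemann surface
(perhaps disconnected) on which $\kappa$ is a local coordinate. The map
$\mu$ from this surface to $\C\sm\{1\}$ is proper: all multipliers tend to
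$\infty$ with $\kappa$, and points of $X$ can collide only when $\mu\to1$.
By Theorem~\ref{ThmCrit}, $\mu$ is an unbranched covering over
$\{0<|\mu|<e^{2\eta}\}\sm\{1\}$. By Lemma~\ref{LemParabolic}, this
covering is trivial over a punctured neighborhood of $1$, and $\kappa$
extends across the puncture on each sheet. The monodromy theorem now gives
(a). Since $\kappa$ is a local coordinate where $\mu\ne1$,
Lemma~\ref{LemParabolic} also gives (b).

Next we show that the maps
\[
 t\mapsto\frac{\Psi_W(t+iy)-\Psi_W(-1+iy)}{\Psi_W'(-1+iy)}\,,
\]
for all $d$, all $W$ and all $y\in\R$, form a locally bounded family
$\mathcal F$ on the half plane $\Re t<2\eta$. Consider a sequence of these
maps; we may assume that the sets $2\pi i\Z-iy$ converge. Take a large
rectangle in the half plane which contains $D(-1,1)$, and remove small
closed disks around the points of the limit set. On the remaining domain,
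Lemma~\ref{LemValence} and part (a) bound the number of times that our
maps take any value, because different multipliers belong to different
orbits.

We now use Montel's theorem on quasi-normal families \cite[Appendix]{Sc}:
a sequence of holomorphic functions on a domain which take the values $0$
and $1$ boundedly often has a subsequence that converges locally uniformly
outside a finite set, either to a holomorphic function or to $\infty$. Our
maps are univalent and normalized on $D(-1,1)$, so the limit is not
$\infty$. By the maximum principle, the convergence extends across the
finite set and across the removed disks inside the rectangle. This proves
local boundedness.

Now let $W$ be a hyperbolic component of exponential maps. As in
\cite{DGH}, we approximate $e^z+\kappa$ by $(1+z/d)^d+\kappa$. This
polynomial is affinely conjugate to $z^d+\kappa'$, where
$\kappa'=(1+\kappa/d)\,d^{-1/(d-1)}$ is an affine function of $\kappa$. So
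the preceding results apply to it. Near $\kappa=\Psi_W(-1)$, the
attracting orbit persists for large $d$, and its multiplier converges to
that of the exponential map. We obtain parametrizations $\Psi_d$ of
polynomial hyperbolic components with $\Psi_d\to\Psi_W$ near $t=-1$. By
local boundedness and Vitali's theorem, they converge on the whole half
plane $\Re t<2\eta$. This extends $\Psi_W$, and its normalizations lie in
the closure of $\mathcal F$.

For fixed $t$, the corresponding polynomial orbits satisfy
$\prod_j|p_j-\kappa|^{1-1/d}=|e^t|$. They stay bounded as $d\to\infty$.
Indeed, if one of their points tended to $\infty$, another would tend to
$\Psi_W(t)$, and its first $n$ iterates would be bounded. So the orbits
subconverge. If $e^t\ne1$, the limit has period $n$ and multiplier $e^t$,
and (a) follows. For the same reason, these limit orbits stay bounded as
$t$ tends to a point of $2\pi i\Z$. Near such a point, we therefore have
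$\Psi_W(t)=\kappa(e^t)$, with $\kappa(\mu)$ as in
Lemma~\ref{LemParabolic}. By Hurwitz's theorem, $\Psi_W'$ has no zeros
outside $2\pi i\Z$. This gives (b).

Finally, the closure of $\mathcal F$ is compact and contains no constant
map. The derivatives of its members have only simple zeros, at mutual
distances at least $2\pi$. By Hurwitz's theorem, along any convergent
sequence in this closure, the functions $|\Psi'|/\delta$ converge locally
uniformly to a continuous positive function; here $\delta$ is defined from
the zeros of $\Psi'$ as in (c). So these functions are uniformly bounded
above and below on the rectangle $-1\le\Re t\le\eta$, $|\Im t|\le10$. This
proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorMandel}]
For $d=2$, the multiplier map $W\to\disk$ is a conformal isomorphism
\cite{DH}, so $\Psi_W(t)=c_W(e^t)$. The set $Z_W$ is $2\pi i\Z$ if $W$ is
primitive, and it is empty otherwise. Apply Theorem~\ref{ThmMain}\,(c) for
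$1/e\le|\mu|\le e^\eta$, and the distortion theorem for $|\mu|\le1/e$.
This gives the estimates in (a) with $|c_W'(0)|$ in place of $\diam W$. By
integration, $\diam W=O(|c_W'(0)|)$. Conversely, $W$ contains a disk of
radius $|c_W'(0)|/4$. This proves (a). Part (b) follows, because the
components are disjoint and lie in a bounded set. In (c), the component
$W'$ is a satellite, and Lemma~\ref{LemParabolic} gives
$|c_{W'}'(1)|=q^{-2}|c_W'(e^{2\pi ip/q})|$. Now apply (a) to both $W$ and
$W'$.
\end{proof}

Exponential hyperbolic components are unbounded, so for them the analogous
statements concern the boundary arcs $\Psi_W([2\pi ik,2\pi i(k+1)])$,
$k\in\Z$. By Theorem~\ref{ThmMain}, consecutive arcs have lengths whose
ratio is bounded by an absolute constant. If $W'$ bifurcates from $W$ at
$\Psi_W(2\pi ip/q)$, with $p/q$ in lowest terms and $q\ge2$, then the two
arcs of $\partial W'$ which meet there have length
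$\asymp q^{-2}|\Psi_W'(2\pi ip/q)|$.

Our estimates concern hyperbolic components only. They do not bound whole
limbs or small copies of the Mandelbrot set, and they prove neither local
connectivity nor density of hyperbolicity. A natural next question is
whether, for each $K$, the multiplier has bounded local valence over the
annulus $1\le|\mu|\le K$, independently of the period. Critical points do
occur for large $K$, so the method of this note does not answer it.

\end{document}
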